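# The transition space for the Lyapunov exponent of quasiperiodic cocycles at every irrational frequency

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every irrational frequency $\alpha$ we find the Gevrey index at which the Lyapunov exponent of quasiperiodic $\mathrm{SL}(2,\mathbb R)$-cocycles loses continuity. It is a number $s(\alpha)\in[1,2]$, given explicitly by the continued fraction of $\alpha$. In particular, discontinuity occurs in $G^s$ for all $s>2$ and all irrational frequencies, and for all $s>1$ if the frequency is exponentially Liouvillean. For almost every frequency we also prove continuity in the critical space $G^2$.

## 1. Introduction

Let $\mathbb T=\mathbb R/\mathbb Z$, let $\alpha$ be irrational and let $A:\mathbb T\to \mathrm{SL}(2,\mathbb R)$ be continuous. Put $A^n(x)=A(x+(n-1)\alpha)\cdots A(x)$. The Lyapunov exponent (LE) is
$$L(A)=\lim_n L_n(A)=\inf_n L_n(A),\qquad L_n(A)=\frac1n\int_{\mathbb T}\log\|A^n(x)\|\,dx .$$
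It is upper semicontinuous in $A$. For a potential $v$ we write $A_v=\begin{pmatrix}v&-1\\1&0\end{pmatrix}$ for the Schrödinger cocycle, with the energy absorbed in $v$.

The Gevrey space $G^s$ consists of the maps for which $\sup_{k,x}\|A^{(k)}(x)\|/(R^kk!^s)$ is finite for some $R$. As in [LTY], the LE is *continuous in $G^s$* if $L(A_j)\to L(A)$ whenever $A_j\to A$ in one of these norms. We denote the convergents of $\alpha$ by $p_n/q_n$.

The LE is continuous in the analytic category for all irrational frequencies [BJ, JKS], and discontinuous in $C^0$ [F, Bo]. Continuity in $G^s$, $s<2$, was obtained for Diophantine frequencies in [K, CGYZ]. X. Wang [W] recently extended it to frequencies with $\log q_{n+1}\le Cq_n^\eta$, provided $s<2-\eta$.

In the other direction, Wang and You [WY] found discontinuity in $C^\infty$, and Ge, Wang, You and Zhao [GWYZ] in $G^s$, $s>2$, both for frequencies of bounded type. Liang, Tao and You [LTY] reached $s>2$ for strong Diophantine frequencies and $s>1+\tau$ when $q_{n+1}\le Cq_n^\tau$. They also treated $C^\infty$ when $\log q_{n+1}\le Cq_n^\delta$ with $\delta<1$, and $C^l$ when $\beta(\alpha):=\limsup q_n^{-1}\log q_{n+1}<\infty$. Xu and Zhang [XZ] produced discontinuity in the energy in the same range $s>1+\tau$. These works contain no Gevrey example at a Liouville frequency and no example with $s<2$, and they leave $s=2$ open.

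**Definition 1.1.** The *transition index* of $\alpha$ is
$$s(\alpha)=1+\limsup_{k\to\infty}\frac{\log^+(1/\omega_k)}{\log q_k},\qquad \omega_k=\sup_{n\ge k}\frac{\log q_{n+1}}{q_n}.$$

Since $\omega_k\ge 1/q_k$ for large $k$, we have $1\le s(\alpha)\le2$.

**Theorem 1.1.** *Let $\alpha$ be any irrational number. The LE is continuous in $G^s(\mathbb T,\mathrm{SL}(2,\mathbb R))$ for $1<s<s(\alpha)$, and has points of discontinuity for $s>s(\alpha)$.*

Both halves hold in a stronger form.

**Theorem 1.2.** *Let $s>1$ and*
$$\Theta_k=q_k^{s-1}\sup_{n\ge k}\frac{1+\log(q_{n+1}/q_k)}{q_n}.$$
*If $\liminf_k\Theta_k<\infty$, then the LE is continuous in $G^s$.*

**Theorem 1.3.** *Let $s>s(\alpha)$. There is an absolute constant $c_0>0$ such that, for every large $\lambda$, there are potentials $\tilde v_j\to v_\infty$ in $G^s$ with*
$$L(A_{v_\infty})\ge\log\lambda-1,\qquad L(A_{\tilde v_j})\le(1-c_0)\log\lambda+1 .$$

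If $s<s(\alpha)$, then $\Theta_k\le 2q_k^{s-1}\omega_k\to0$ along a subsequence. So these two theorems imply Theorem 1.1.

**Corollary 1.4.**

1. *For every irrational $\alpha$, the LE is discontinuous in $G^s$ for all $s>2$, in $C^\infty$, and in every $C^l$.*
2. *For almost every $\alpha$, and for every $\alpha$ of bounded type, the LE is continuous in $G^s$ if and only if $s\le2$.*
3. *If $\beta(\alpha)>0$, the LE is discontinuous in $G^s$ for every $s>1$.*
4. *If $\log q_{n+1}\asymp q_n^\eta$ with $0<\eta<1$, then $s(\alpha)=2-\eta$.*

*Proof.* Only (2) needs an argument. By ergodicity of the Gauss map, for almost every $\alpha$ there are a constant $C$ and infinitely many $k$ such that the partial quotients satisfy $a_{k+i}\le Ci^2$ for all $i\ge1$. Since $q_{k+i}\ge2^{(i-1)/2}q_k$, the numbers $\Theta_k$ with $s=2$ are bounded along these $k$. ∎

Thus Problems 1, 2 and 3 of [LTY] all have negative answers: good rational approximation can only lower the transition index. Theorem 1.2 contains the theorem of [W], and (4) shows that its exponent $2-\eta$ cannot be improved. We do not decide the endpoint $s=s(\alpha)$ for a general frequency.

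We now describe the ideas. The discontinuity comes from the cancellation mechanism of [WY], which builds on [Y]. The use of Gevrey cutoffs follows [GWYZ], and logarithmic interpolation of cutoffs appears in [XZ]. The obstacle to Liouville frequencies is that an orbit crosses the critical interval in a long run of consecutive returns, during which hyperbolicity is lost. We place a potential well with an exact positive solution along the run. The whole run then acts as one site, on which the potential can again be prescribed freely.

For $s<2$, cutoffs at the natural scale are too expensive. We use trigonometric polynomials with many zeros instead, and we solve the well by an iteration of Neishtadt's type [N].

For continuity we use the Fourier truncations of [K], the avalanche principle of [GS], and hyperbolicity at complex heights in the spirit of [AJS]. The new point is to glue the subharmonic functions of all scales into one function on a fixed strip.

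Section 2 contains the tools for the examples, and Section 3 proves Theorem 1.2. Section 4 deduces Theorem 1.3 from one proposition, which is proved in Sections 5 and 6.

## 2. Reduction to returning sites

We use freely that $1/(2q_{n+1})<\|q_n\alpha\|<1/q_{n+1}$, and that $\|j\alpha\|\ge\|q_n\alpha\|$ for $0<j<q_{n+1}$. We also use Furman's theorem [F] in the following form.

**(F)** *For continuous $A$ and $\varepsilon>0$ there is $n_0$ such that $\|B^n(x)\|\le e^{n(L(A)+\varepsilon)}$ for all $x$, all $n\ge n_0$, and all real or complex $B$ in a $C^0$-neighborhood of $A$.*

### 2.1. Gevrey jets

Fix $1<\nu<s$. At a point $x$ put
$$\|f\|_R=\sum_{k\ge0}\frac{|f^{(k)}(x)|}{R^kk!^\nu},\qquad [f]_R=\|f\|_R-|f(x)| .$$
This is a Banach algebra norm on jets at $x$. In the constructions, $O(\cdot)$ and $o(\cdot)$ refer to it. For $R'\ge R$, and for $f>0$ in the second inequality,
$$[f]_{R'}\le \tfrac R{R'}[f]_R,\qquad \|f^{\pm1}\|_R\le f(x)^{\pm1}e^{[\log f]_R},\qquad \|f^{(j)}\|_{2^\nu R}\le(2^\nu R)^jj!^\nu\|f\|_R. \tag{2.1}$$
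A cutoff $0\le\theta\le1$ with transition length $\ell$ can be chosen so that $[\theta]_R\le C/(\ell R)$ for $R\ge C/\ell$.

Potentials are measured in the submultiplicative norm $|f|_s=\sup_x\sum_k|f^{(k)}(x)|/k!^s$. For $f$ on $\mathbb T$,
$$|f|_s\le e^{CR^{1/(s-\nu)}}\sup_x\|f\|_R,\qquad |f|_s\le e^{CR^{1/(s-\nu)}}\Big(\sup_x|f|\cdot\sup_x\|f\|_R\Big)^{1/2}. \tag{2.2}$$
The first bound follows from $R^k/k!^{s-\nu}\le e^{CR^{1/(s-\nu)}}$. The second also uses Kolmogorov's inequality $\sup|f^{(k)}|^2\le4\sup|f|\,\sup|f^{(2k)}|$.

### 2.2. The reduced operator

Let $(H\varphi)_j=v(x+j\alpha)\varphi_j-\varphi_{j+1}-\varphi_{j-1}$. All our potentials satisfy $|v|\le\lambda+2$. Constants may depend on $\lambda,\alpha,s$ unless they are called absolute.

Let $I$ be a finite union of intervals, with minimal returning time $N(I)$. The times $j$ with $x+j\alpha\in I$ are the *sites*. Eliminating all other times by a Schur complement gives a Jacobi matrix on the sites, with diagonal entries $D$ and entries $-J$ on the *bonds* between consecutive sites. If $x\in I$ has first returning time $r=r(x)$, then
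$$1/J(x)=\det H|_{[1,r-1]} .$$
Derivatives of $D$ and $J$ are taken with the returning times frozen.

Reductions can be performed in stages. Adding to $v$ a function $p$ supported in $I$ adds $p$ to $D$ and leaves $J$ unchanged. We call $(v,I)$ *$(\Lambda,R)$-regular* if
$$0<J\le e^{-\Lambda r},\qquad [\log J]_R\le r\qquad\text{on } I .$$
Since $J\ge(\lambda+4)^{-r}$, this gives $\|\log J\|_R\le Cr$. We always have $\Lambda\ge\log\lambda-1\ge10$.

A site with $D>0$ is *$\eta$-dominated* if $\|J/D\|_R\le\eta$ for both of its bonds.

**Lemma 2.1.** *Suppose the sites $1,\dots,n-1$ are $\eta$-dominated, with $\eta\le1/10$. Eliminating them changes $D_0$ by at most $2\eta\|J_0\|_R$, and similarly $D_n$. It produces a bond with*
$$\log J'=\sum_{j=0}^{n-1}\log J_j-\sum_{j=1}^{n-1}\log D_j+O(n-1).$$

*Proof.* The eliminated block is $\operatorname{diag}(D_j)(1-\mathcal B)$, where the rows of $\mathcal B$ have norm sum at most $2\eta$. Also $J'$ is $\prod J_j$ divided by the determinant of the block. Expand $(1-\mathcal B)^{-1}$ and $\log\det(1-\mathcal B)$ in powers of $\mathcal B$. ∎

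The next lemma eliminates sites that are not dominated. Consider disjoint blocks of consecutive sites, called *runs*, each with a *center* labelled $0$. Suppose each run carries a positive solution
$$D_j\psi_j=J_j\psi_{j+1}+J_{j-1}\psi_{j-1},\qquad\psi_0=1 .$$

**Lemma 2.2.** *Let $K$ be large, $B^{100}\le e^K$, $\eta\le1/100$ and $(2\eta)^{d-1}\le e^{-10K}$. Assume:*

(a) *Each run has at most $B$ sites, $\|J^{\pm1}\|_R\le B$ on its bonds, and $\|\psi_j/\psi_i\|_R\le B$ whenever $i$ lies between $0$ and $j$.*

(b) *The sites outside the runs, and the last $d$ sites at both ends of each run, are $\eta$-dominated. At these last sites the outward ratio of consecutive values of $\psi$ has norm at most $1$.*

*Add $p_j$ to $D_j$ at interior sites of the runs, where $\|p_j\|_R\le2e^{-K}$, and reduce to the centers. Then*
$$\Big\|D'-\sum_jp_j\psi_j^2\Big\|_R\le e^{-3K/2}.$$
*Moreover, $\log J'$ is given by the formula of Lemma 2.1, in which a half-run $[0,l]$ counts as one bond of value $J_{l-1}\psi_{l-1}\le1$.*

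*Proof.* On a half-run put $w_j=\psi_{j+1}/\psi_j$, $\varrho_j=(J_j\psi_j\psi_{j+1})^{-1}$ and $\varrho=\sum_{j<l}\varrho_j$. At the last $d$ sites,
$$w_{j-1}=\frac{J_{j-1}}{D_j-J_jw_j},\qquad\frac{\varrho_{j-1}}{\varrho_j}=\frac{J_jw_j}{D_j-J_jw_j},$$
and both have norm at most $2\eta$. Together with (a), this gives $\|\psi_{l-1}\|_R\le e^{-9K}$ and $\|\varrho/\varrho_{l-1}-1\|_R\le1/20$.

The Green function of $[1,l-1]$ is
$$\mathcal G(i,j)=\psi_i\psi_j\,\varrho^{-1}\sum_{k<i}\varrho_k\sum_{j\le k<l}\varrho_k\qquad(i\le j),$$
so $\|\mathcal G(i,j)\|_R\le2B^4$.

First let $p=0$. Eliminating $[1,l-1]$ gives the bond $1/(\varrho\psi_l)=J_{l-1}\psi_{l-1}\varrho_{l-1}/\varrho$. It changes $D_l$ by $(J_{l-1}/w_{l-1})(\varrho_{l-1}/\varrho-1)$, which is a relative change of norm at most $1/10$. After both half-runs are eliminated, the center has diagonal entry $1/\varrho^++1/\varrho^-=O(e^{-8K})$.

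Now add $p$ and use the resolvent expansion. The bond is divided by $\det(1+\mathcal Gp)=1+O(e^{-K/2})$, and $D_l$ changes by a relative amount $O(e^{-K/2})$. The center changes by $\sum p_jh_j^2+O(B^{16}e^{-2K})$, where $h_0=1$ and
$$h_j=J_0\mathcal G(1,j)=\psi_j\Big(1-\varrho^{-1}\sum_{k<j}\varrho_k\Big).$$
By (a), $h_j^2=\psi_j^2+O(e^{-7K})$. All remaining sites other than the centers are $\frac1{10}$-dominated, so Lemma 2.1 finishes the proof. ∎

## 3. Proof of Theorem 1.2: Continuity of LE

For a function $U$ on a strip, write $\bar U(y)=\int_0^1U(x+iy)\,dx$.

**Lemma 3.1.** *Let $U\le M$ be continuous, subharmonic and $1$-periodic on $|\operatorname{Im}z|<h\le1$, with $\bar U(0)\ge M-\varepsilon$. Then for $0<y\le h/4$,*
$$\frac1y\int_y^{2y}\operatorname{Var}_{\mathbb T}U(\cdot+it)\,dt\le\frac{C\varepsilon}h\log\frac hy .$$

*Proof.* Take the Riesz decomposition $M-U=u_0+\int\mathcal G(\cdot,w)\,d\mu(w)$ on the cylinder, with $u_0\ge0$ harmonic. Averaging at height $0$ gives
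$$\bar u_0(0)+\pi\int(h-|\operatorname{Im}w|)\,d\mu(w)\le\varepsilon .$$
By Harnack's inequality, $|\nabla u_0|\le Cu_0/h$ for $|\operatorname{Im}z|\le h/2$. So $u_0$ has variation at most $C\varepsilon/h$ at these heights.

The function $\mathcal G$ is the periodization of the Green function of the strip, which is unimodal on horizontal lines. Its variation at a height $|t|\le h/2$ is therefore at most
$$C\big(1-|\operatorname{Im}w|/h\big)\big(1+\log^+(h/|t-\operatorname{Im}w|)\big).$$
Average in $t$ and integrate in $w$. ∎

We use the avalanche principle [GS] in the following form. If $g_i\in \mathrm{SL}(2,\mathbb C)$ satisfy $\|g_i\|\ge\mu\gg1$ and $\|g_{i+1}g_i\|\ge\mu^{-1/2}\|g_{i+1}\|\|g_i\|$, then
$$\log\|g_l\cdots g_1\|=\sum_{i=1}^{l-1}\log\|g_{i+1}g_i\|-\sum_{i=2}^{l-1}\log\|g_i\|+O(l\mu^{-1/2}). \tag{3.1}$$
This holds for complex matrices and for all $l\ge2$. Indeed, in singular bases the cone of slope at most $\mu^{-1}$ is invariant. On this cone, $g_{i+1}$ multiplies the first coordinate by a number of modulus $(1+O(\mu^{-1/2}))\|g_{i+1}g_i\|/\|g_i\|$.

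Let $A_m\to A$ in a Gevrey norm. By upper semicontinuity we may assume $L:=L(A)>0$, and we must show $\liminf L(A_m)\ge L$. We choose, in this order, a large $C_0$, a small $\varepsilon$, a large $k$ from a subsequence on which $\Theta_k$ is bounded, and a large $m$. Write $A'=A_m$.

**Truncation.** For $j\ge k$, let $N_j$ be the power of two in $[C_0q_j,2C_0q_j)$. The Fourier coefficients of $A'$ are $O(e^{-c|n|^{1/s}})$, uniformly in $m$. Truncate the series at degree $CN_j^s$ and divide by the square root of the determinant.

This gives $\mathrm{SL}(2,\mathbb C)$-valued maps $B_j$, real on $\mathbb R$ and holomorphic on $|\operatorname{Im}z|\le h_j=cN_j^{1-s}$. For any prescribed $C_1$, we can arrange that
$$\|B_j-A'\|\le e^{-C_1N_j}\ \text{ on }\mathbb R,\qquad \|B_{j+1}-B_j\|\le e^{-C_1N_j}\ \text{ on }|\operatorname{Im}z|\le h_{j+1}.$$
Take $C_1$ so large that the corresponding products of length at most $2N_j$ differ by at most $e^{-N_j}$.

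Each $B_j(\cdot+iy)$ is uniformly close to $A$. So by (F), the subharmonic functions $u^j_n=\frac1n\log\|B_j^n\|$ are at most $L+\varepsilon$ for $n\ge N_k$.

Put $h=h_k$ and $y_j=16^{k-j-1}h_{j+1}$. Then $\log(h/y_j)\le C(1+\log(q_{j+1}/q_k))$. Hence
$$\frac{\log(h/y_j)}{hq_j}\le C(C_0)\,\Theta_k,\qquad\text{and so}\qquad \log(h/y_j)=o(N_j)\ \text{ as }k\to\infty, \tag{3.2}$$
uniformly in $j$.

**Claim.** For $j\ge k$ and every multiple $n$ of $N_j$, there is a continuous, $1$-periodic, subharmonic function $U=U^j_n$ on $|\operatorname{Im}z|<h$, even in $y=\operatorname{Im}z$, such that:

(i) $U=u^j_n$ for $|y|\le y_{j-1}$ if $j>k$, and everywhere if $j=k$;

(ii) $U\le L+2\varepsilon$ and $|U(z+\alpha)-U(z)|\le C/n$;

(iii) $\bar U(0)\ge L-C\varepsilon$, which for $j=k$ is required only for $n=N_k,2N_k$.

The constants are independent of $j$.

For $j=k$ the claim holds because $L_n(A)\ge L$ and $m$ is large. Assume it for $j$.

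**Good heights.** Lemma 3.1 gives heights $t_1\in[y_j,2y_j]$ and $t_2\in[3y_j,6y_j]$ at which both $U^j_{N_j}$ and $U^j_{2N_j}$ have variation at most $C\varepsilon h^{-1}\log(h/y_j)$.

By (ii), each of these two functions is within $C/C_0$ of its Birkhoff average of length $q_j$. By the Denjoy–Koksma inequality and (3.2), that average is within $C(C_0)\Theta_k\varepsilon$ of $\bar U(t_i)$. Also $\bar U(t_i)\ge\bar U(0)$, since $\bar U$ is convex and even. Therefore
$$u^j_{N_j},\ u^j_{2N_j}\ge0.99L\qquad\text{on the whole lines }|y|=t_1,t_2 .$$
So (3.1) applies on these lines to the blocks of length $N_j$ of both $B_j$ and $B_{j+1}$. It gives, for all multiples $n$ of $N_j$,
$$|u^{j+1}_n-u^j_n|\le e^{-cN_j}\qquad(|y|=t_1,t_2).$$
For $j=k$ it also gives $\bar u^k_n(t_2)\ge L-C\varepsilon$ for all such $n$.

**Gluing.** Let $b_j(y)=4e^{-cN_j}(|y|/y_j-5/2)$, a convex function of $y$. Define
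$$U^{j+1}_n=\begin{cases}u^{j+1}_n,&|y|\le t_1,\\ \max(u^{j+1}_n,\ U^j_n+b_j),&t_1\le|y|\le t_2,\\ U^j_n+b_j,&|y|\ge t_2.\end{cases}$$
In the maximum, the first function is strictly larger at $t_1$ and the second is strictly larger at $t_2$. So $U_n^{j+1}$ is continuous and subharmonic.

Property (i) is clear. Property (ii) holds because $\sum_j\sup b_j\le\varepsilon$ by (3.2). At the height $t_2\le h/2$ of the *first* step we always have $U^{j+1}_n\ge u^k_n$, whose mean is at least $L-C\varepsilon$. Convexity of $\bar U$ and the bound $U\le L+2\varepsilon$ then give (iii), with no accumulation of errors. This proves the claim.

By (i) and (iii), $L_{N_j}(A')\ge L-C\varepsilon-o(1)$ as $j\to\infty$. Hence $L(A_m)\ge L-C\varepsilon$ for all large $m$. ∎

## 4. Proof of Theorem 1.3: Discontinuity of LE

**Proposition 4.1.** *Let $s>s(\alpha)$ and let $\lambda$ be large. There are potentials $v_j,\tilde v_j$, bounded by $\lambda+2$, with the following properties.*

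1. *Both sequences converge in the norm $|\cdot|_s$ to the same $v_\infty$.*
2. *There are intervals $I^{(j)}$ with $N(I^{(j)})\to\infty$ such that $(v_j,I^{(j)})$ is $(\log\lambda-1,R_j)$-regular for some $R_j$.*
3. *There are $\mu_j,\vartheta_j\in(0,1)$ with $\mu_j\log(1/\vartheta_j)\ge c_0\log\lambda$ such that the following holds. Some reduction of the operator with potential $\tilde v_j$ has, uniformly in $x$, a space of dimension $\mu_jn-o(n)$ of vectors supported in $[1,n]$ on which its norm is at most $\vartheta_j$.*

### 4.1. The lower bound of LE

The number $1/J$ is an entry of $A_{v_j}^{r-1}$ at some point, and $r\to\infty$ with $j$. So (2) and (F) give $L(A_{v_\infty})\ge\log\lambda-1$.

### 4.2. The upper bound of LE

Extend the vectors in (3) to $\mathbb Z$ by solving $H\varphi=0$ between the sites. This does not decrease $\|\varphi\|$, and $H\varphi$ is then the reduced operator applied to the original vector.

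So $H|_{[1,n]}$ has $\mu_jn-o(n)$ singular values that are at most $\vartheta_j$. The others are at most $\lambda+4$. The entries of $A^n_{\tilde v_j}$ are, up to sign, determinants of such restrictions. Hence
$$L(A_{\tilde v_j})\le\log(\lambda+4)-c_0\log\lambda .\qquad∎$$

It remains to prove Proposition 4.1. Section 5 treats $s>2$ and Section 6 treats $s(\alpha)<2$. Together they cover every $s>s(\alpha)$.

## 5. Proof of Proposition 4.1 for $s>2$

Choose $a>0$ and $\nu-1$ so small that $(1+11a)/(s-\nu)<1-5a$. This is the only use of $s>2$.

Let $I$ be a half-open interval of length $\ell$. Then $q:=N(I)$ is the denominator $q_n$ with $\|q_n\alpha\|<\ell\le\|q_{n-1}\alpha\|$. Write $Q=q_{n+1}$, $\delta=\|q\alpha\|$ and $R=\ell^{-1-a}$. We construct a sequence of pairs $(v,I)$ such that:

- **(S1)** $\ell\ge q^{-1-a}/10$, or $Q<q^{1+3a}$;
- **(S2)** $(v,I)$ is $(\Lambda,R)$-regular;
- **(S3)** $\|\log D\|_R\le2q^{1-a}$ and $D\le e^{-q^{1-5a}}$.

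Property (S1) gives $\ell\ge q^{-1-3a}/2$, so $R\le q^{1+5a}$.

Every perturbation below is, on its support, a sum of a few cutoffs times functions $f$ with $0<f\le e^{-q^{1-5a}}$ and $[\log f]_R\le Cq$. By (2.1) and (2.2) at the radius $q^{1+11a}$, such a perturbation $p$ satisfies
$$|p|_s\le e^{-q^{1-5a}/2}. \tag{5.1}$$

We start from $v\equiv\lambda$, $\ell=\|q_{n-1}\alpha\|$ with $n$ large, and $\Lambda=\log\lambda-\frac12$. Everything holds except the last bound in (S3). The only consequence is that the first perturbation is not small. It leaves $0\le v\le\lambda+1$.

### 5.1. The shrinking step

This step is used unless both $Q\ge q^{1+3a}$ and $\ell\le q^{-1-a}$.

The forward and backward returning times have at most four discontinuities in $I$. So $D$ is smooth on some subinterval of length $\ell/5$. Take a cutoff $\theta$ supported there and equal to $1$ on an interval $I'$ of length $\ell/10$. Change $v$ so that $D$ becomes
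$$D^{1-\theta}e^{-\theta q^{1-a}} .$$
The logarithm of this function has norm at most $3q^{1-a}$, so all sites are $e^{-q}$-dominated. Reduce to $I'$ by Lemma 2.1. We obtain
$$D'=e^{-q^{1-a}}+O(e^{-q}),\qquad \Lambda'=\Lambda-4q^{-a},\qquad[\log J']_R\le2r .$$
Since $R'\ge10R$ and $q\le q'\le10/\ell\le20q^{1+3a}$, properties (S2) and (S3) hold for $I'$. If $q'=q$, then (S1) holds by the rule for using this step. If $q'>q$, then $\ell'>1/(20q')$, and (S1) holds again.

### 5.2. The well step

Now let $Q\ge q^{1+3a}$ and $q^{-1-a}/10\le\ell\le q^{-1-a}$. Then $\delta\ll\ell$. Use a coordinate $t$ centered in $I$, oriented so that the return map is $t\mapsto t+\delta$ on the middle part of $I$. There $D$ and $J$ are smooth.

Let $\theta$ be a cutoff equal to $1$ for $t\le-\ell/8$ and to $0$ for $t\ge-\ell/16$. Put
$$w(t)=\Big(\frac{D(t)}{J(t)}\Big)^{\theta(t)}\Big(\frac{J(t)}{D(t+\delta)}\Big)^{\theta(-t)},\qquad \widehat D(t)=J(t)w(t)+\frac{J(t-\delta)}{w(t-\delta)} .$$
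For $\ell/7\le|t|\le\ell/3$, one term of $\widehat D$ equals $D(t)$ and the other has the form $J^2/D$. So $\widehat D=D(1+O(e^{-q}))$ there.

Add $\chi_1(\widehat D-D)$ to $v$, where the cutoff $\chi_1$ is $1$ on $|t|\le\ell/4$ and is supported in $|t|\le\ell/3$. Each term of $\widehat D$ is at most a value of $D$ or of $J$, so (5.1) applies.

Take as runs the passages through $|t|\le\ell/5$, and as centers the visits to $I'=[-\delta/2,\delta/2)$. The products of the ratios $w$ give an exact solution $\psi$ on each run. It is nonincreasing away from the center and equals $1$ for $|t|\le\ell/16$.

For $R'\ge\delta^{-1-a}$, the sum of $[\log w]_{R'}$ over a run is at most $Cq(\ell/\delta)R/R'\le Cq$. Therefore Lemma 2.2 applies at radius $R'$ with
$$K=Q^{1-a}\ge q^{1+a},\qquad B=Qe^{Cq},\qquad\eta=e^{-q},\qquad d=\lfloor\ell/(20\delta)\rfloor .$$
Indeed, $dq\ge q^{-a}Q/300\gg K$.

Let $\chi$ be a cutoff supported in $|t|\le\ell/16$ and equal to $1$ on $|t|\le\ell/32$. Put $Z(t)=\sum_j\chi(t+j\delta)$. We have $N(I')=Q$, and two half-runs last at most $q\ell/\delta\le2q^{-a}Q$. So Lemma 2.2 gives the following property, with $\Lambda'=\Lambda-Cq^{-a}$.

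> **(Free state of scale $Q$.)** The interval $I'$ has length $\delta$. For every $\delta$-periodic function $P(t)$ with $\|P\|_{R'}\le e^{-K}$, the pair $(v+\chi P,I')$ is $(\Lambda',R')$-regular, and its diagonal satisfies $\|D'-ZP\|_{R'}\le e^{-3K/2}$. Here $K=Q^{1-a}$, and $Z$ is smooth with $1\le Z\le Q^2$ and $[\log Z]_{R'}\le1$.

Taking $R'=\delta^{-1-a}$ and $P\equiv e^{-K}$ gives (S1)–(S3) for $I'$.

### 5.3. Conclusion

Each denominator $q$ is used in at most $C\log q$ steps. So the perturbations are summable by (5.1), and the total loss in $\Lambda$ is below $1/2$ if we start at a large scale.

Whenever $q$ has just increased, we have $q\ell\ge1/20$. Let $(v_j,I^{(j)})$ be the pairs at these moments. With $\theta$ as in §5.1, put $\tilde v_j=v_j-\theta D$. By (5.1), $|\tilde v_j-v_j|_s\to0$.

For $\tilde v_j$ the reduced diagonal vanishes on an interval of length $\ell/10$. The vectors supported on the corresponding sites give (3), with $\mu_j=\ell/10$ and $\vartheta_j=2e^{-\Lambda q}$. ∎

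## 6. Proof of Proposition 4.1 for $s(\alpha)<2$

Choose $\sigma$ with $s(\alpha)-1<\sigma<\min(1,s-1)$, so that $\omega_k>q_k^{-\sigma}$ for all large $k$. Take $a\in(0,\sigma)$ small, with
$$\sigma+3a<1,\qquad(1+\sigma+a)/s<1-2a .$$
Put $\gamma=a/10$ and $\nu=1+\gamma/4$. We also take $a$ small compared with $s-1$, so that $C\gamma/(s-\nu)<1/2$ for the absolute constants $C$ below.

We use free states with $R'=Q^2$ and $|\chi|_s\le e^{\sqrt Q}$. There are arbitrarily large consecutive denominators with $q\le Q^\gamma$. Running §5.1 and §5.2 from $v\equiv\lambda$ at such a $q$ gives a first free state, of arbitrarily large scale and with $\Lambda\ge\log\lambda-\frac34$. Smallness is not needed for these finitely many steps.

**Proposition 6.1.** *A free state of large scale $Q_0=q_k$, with potential $v$, leads to a free state of larger scale, with potential $v'$, such that*
$$|v'-v|_s\le e^{-\sqrt{Q_0}},\qquad \Lambda'\ge\Lambda-CQ_0^{-a},$$
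*and $v'$ has property (3) of Proposition 4.1.*

Iterating this proves Proposition 4.1, with $\tilde v_j=v_j$. For (2), take $P=0$.

We now prove Proposition 6.1. Let $I_0$ be the interval of the given state and $\delta_0$ its length. Put $K=Q_0^{1-a}$ and $M=\lceil Q_0^{\sigma+a}\rceil$, so that $M\log Q_0=o(K)$. All $o(1)$ terms are uniform as $Q_0\to\infty$.

Let $n\ge k$ be the first index with $\log q_{n+1}>q_nQ_0^{-\sigma}$. Write $q=q_n$, $Q=q_{n+1}$ and $\delta=\|q\alpha\|$. Then
$$q=Q^{o(1)},\qquad e^{q/M}=Q^{o(1)},\qquad \log q_{l+1}\le q_lQ_0^{-\sigma}\quad(k\le l<n). \tag{6.1}$$

### 6.1. Critical points and returning times

We place $g$ zeros of order $2m$ in $I_0$, where $gm=M$. They form a set $X=\{x_0,\dots,x_{g-1}\}$. Put $T=q/g$.

**Case A: $q\le Q_0^{10}$.** Take $g=1$ and $m=M$, and let $x_0$ be the center of $I_0$.

**Case B: $q>Q_0^{10}$.** Take $g=M$ and $m=1$. Choose $x_b=j_b\alpha\in I_0$, with $j_b\in[bT,(b+\frac12)T)$, at distance at least $Q_0^{-6}$ from $\partial I_0$ and such that
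$$\|x_b-x_{b'}+r\alpha\|\ge Q_0^{-6}(1+|r|)^{-2}\qquad(b\ne b',\ |r|\le\sqrt q). \tag{6.2}$$
This can be done one $b$ at a time. Returning times to $I_0$ are at most $2Q_0$, so there are at least $T/(5Q_0)$ candidates for $j_b$. The candidate points are $1/(2q)$-separated. Hence at most $Cg(qQ_0^{-6}+\sqrt q)<T/(5Q_0)$ of them are excluded.

Define numbers $\bar\rho_i$ by $\bar\rho_{i+1}=\bar\rho_i^4$ and $\bar\rho_{i_*}=\rho_*:=1/(200q)$. In Case A take $i_*=1$. In Case B take $i_*$ so that $Q_0^{-36}<\bar\rho_1\le Q_0^{-9}$.

For $1\le i\le i_*+1$, let $I_i$ be the $\rho_i$-neighborhood of $X$. Here $\rho_i\in[\bar\rho_i,2\bar\rho_i]$, and $\rho_i=\bar\rho_i$ for $i\ge i_*$. Put $R_i=\bar\rho_i^{-2}$ and $N_i=N(I_i)\ge Q_0$. We write $D_i$ for the diagonal of the reduction to $I_i$.

For $1\le i<i_*$, choose $\rho_i$ so that no point $x_b+j\alpha$ with $|j|\le2/\bar\rho_i$ lies within $3\bar\rho_{i+1}$ of $\partial I_i$. This excludes a set of radii of measure at most $Cg^2\bar\rho_i^3<\bar\rho_i$. Points of $I_{i+1}$ return to $I_i$ within time $2/\bar\rho_i$, so $D_i$ is smooth on $I_{i+1}$.

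At level $i_*$, use the coordinate $x_b+t$, oriented as in §5.2. Since $\|j\alpha\|>2\rho_*$ when $|j|<2q$ and $q\nmid j$, the return map for $|t|\le\rho_*/2$ is
$$(0,t)\to(1,t)\to\dots\to(g-1,t)\to(0,t+\delta),$$
with times between $T/2$ and $2T$. In particular, $D_{i_*}$ is smooth there.

**Lemma 6.2.** *In Case B, let $1\le i\le i_*$. Then $N_i\ge cQ_0^\sigma\log(1/\rho_i)$. Along an orbit segment of length $r$ between consecutive visits to $I_i$, the sum of $\log^+(\rho_1/\operatorname{dist}(\cdot,X))$ over the interior points is at most $CQ_0^{-\sigma}r$.*

*Proof.* Let $\rho_*\le\rho\le\rho_1$, and consider two visits to the $\rho$-neighborhood of $X$ at time distance $r'$. If they are near different points of $X$, then (6.2) gives $r'\ge\rho^{-1/7}$. If they are near the same point and $q_l\le r'<q_{l+1}$, then $\rho>1/(4q_{l+1})$. By (6.1), either $\log(1/(4\rho))\le Q_0^{-\sigma}r'$ or $r'\ge q$. This proves the first assertion.

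The sum equals $\int_{\rho_i}^{\rho_1}\mathcal N(\rho)\,d\rho/\rho$, where $\mathcal N(\rho)$ counts the interior points within $\rho$ of $X$. Now let $q_l\le r<q_{l+1}$.

For $\rho\ge1/(4q_l)$, splitting the segment into blocks of length $q_l$ gives $\mathcal N(\rho)\le Cgr\rho$. For smaller $\rho$, the first paragraph gives
$$\mathcal N(\rho)\le r\rho^{1/7}+\frac r{q_l}\mathbf 1_{\rho>1/(4q_{l+1})}.$$
The last term contributes at most $rq_l^{-1}\log q_{l+1}\le Q_0^{-\sigma}r$ if $l<n$, and at most $Cr/q$ if $l\ge n$. The other terms contribute at most $Cr(g\rho_1+\rho_1^{1/7})$. ∎

In both cases we conclude that
$$K+m\log(1/\rho_i)=O(Q_0^{-a}N_i)\qquad(1\le i\le i_*). \tag{6.3}$$

### 6.2. Reduction to the last level

Let
$$P_0(x)=e^{-1.1K}\prod_b\sin^{2m}\frac{\pi(x-x_b)}{\delta_0}.$$
On $I_0$ we have $P_0\ge e^{-1.2K}\operatorname{dist}(x,X)^{2m}$, and $[\log P_0]_{R_i}\le1$ outside $I_i$. On $I_1$ we can write $P_0=t^{2m}U_b$, with $U_b\ge e^{-1.2K}$ and $[\log U_b]_{R_1}\le1$.

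Let $\operatorname{jet}f\in\mathbb R^{2M}$ be the list of derivatives of $f$ of order less than $2m$ at the points of $X$. Let $\Xi_1$ be the cube $|\xi|\le e^{-1.4K}$ in $\mathbb R^{2M}$.

Newton's interpolation formula in the variable $e^{2\pi ix/\delta_0}$ gives a real $\delta_0$-periodic trigonometric polynomial $Y_\xi$, linear in $\xi$ and of degree at most $2M$, with
$$\operatorname{jet}(ZY_\xi)=\xi,\qquad \sup|Y_\xi|\le|\xi|e^{CM\log Q_0}.$$
Put $P=P_0+Y_\xi$. For $\xi\in\Xi_1$, Bernstein's inequality gives $\|P\|_{Q_0^2}\le e^{-K}$ and
$$|\chi P|_s\le\exp\big(\sqrt{Q_0}+C(MQ_0)^{1/s}-K\big)\le e^{-K/2}. \tag{6.4}$$
We now work with the potential $v+\chi P$. The free state gives $D_0=ZP_0+O(e^{-1.3K})$.

For $i\ge1$ put $\varepsilon_i=e^{-10K}\rho_i^{100m}$. For $i<i_*$ let
$$\Xi_{i+1}=\{\xi\in\Xi_i:|\operatorname{jet}D_i|\le\varepsilon_i\}.$$

**Lemma 6.3.** *For $1\le i\le i_*$ and $\xi\in\Xi_i$:*

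(a) *$(v+\chi P,I_i)$ is $(\Lambda-CQ_0^{-a},R_i)$-regular;*

(b) *$\|D_i-D_{i-1}\|_{R_i}\le e^{-N_{i-1}}$ on $I_i$, where $N_0=Q_0$;*

(c) *$\|D_i/(ZP_0)-1\|_{R_{i+1}}=o(1)$ on $I_i\setminus I_{i+1}$.*

*Proof.* We use induction on $i$. Statement (c) holds for $i=0$, because $m\log(1/\rho_1)=o(K)$.

By (a) and (c) at level $i-1$, and by (6.3), the sites of $I_{i-1}\setminus I_i$ are $e^{-N_{i-1}}$-dominated. Lemma 2.1 gives (b).

Add up the formulas of Lemma 2.1 over all levels so far. Each site of $I_0$ is eliminated once. So $\log J$ is the sum of the terms $\log J$ of level $0$, minus the sum of $\log(ZP_0)+O(1)$ over at most $r/Q_0$ sites. The lower bound for $P_0$, together with Lemma 6.2 in Case B, gives (a).

For $i=1$, (c) follows from $D_1=ZP_0+O(e^{-1.3K})$. Let $i\ge2$. On $I_i$, write the smooth function $D_{i-1}-ZP_0$ as
$$(D_1-ZP_0)+\sum_{l=1}^{i-2}(D_{l+1}-D_l).$$
By (b), (2.1) and (6.3), its derivative of order $2m$ has norm at most $e^{-1.25K}$. Its jet is at most $\varepsilon_{i-1}$. Taylor's formula with integral remainder then gives
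$$D_i=ZP_0+t^{2m}O(e^{-1.25K})+O(\varepsilon_{i-1}).$$
Since $\varepsilon_{i-1}\rho_{i+1}^{-2m}\le e^{-9K}$, this proves (c). ∎

Let $\xi\in\Xi_{i_*}$ and $|t|\le\rho_*/2$. From now on, $D_b(t)$ denotes the diagonal entry at the site $(b,t)$ of level $i_*$, and $J_b(t)$ the bond leaving that site. Put
$$J_{-1}(t)=J_{g-1}(t-\delta),\qquad J_*=J_0(0),\qquad V_b=D_b-J_b-J_{b-1}.$$
Define $y_b$ by
$$t^2y_b=V_b-(\text{Taylor polynomial of }V_b\text{ of degree}<2m)+\mathbf 1_{m>1}J_*t^2 .$$
The Taylor argument in Lemma 6.3 gives
$$y_b=t^{2m-2}ZU_b(1+o(1))+\mathbf 1_{m>1}J_*$$
at radius $R_{i_*+1}=Q^{o(1)}$. We claim that
$$\frac{J_b(0)}{J_*},\ \frac{y_b(0)}{J_*}=Q^{o(1)},\qquad \Big\|\frac{J_b}{J_b(0)}\Big\|_{Q^\gamma},\ \Big\|\frac{y_b}{y_b(0)}\Big\|_{Q^\gamma}\le C\quad(|t|\le Q^{-\gamma}). \tag{6.5}$$
In Case B, the values $J_b(0)$ and $y_b(0)$ lie in $[e^{-CT},1]$, and $e^T=Q^{o(1)}$ by (6.1). In Case A, $y_0(0)=J_*\ge e^{-Cq}$, while $\|t^{2m-2}\|_{Q^\gamma}\le(2Q^{-\gamma})^{2m-2}\ll e^{-Cq}$ by (6.1). The remaining factors have logarithms of seminorm $O(1)$ at a radius $Q^{o(1)}$. This proves (6.5).

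### 6.3. An approximate solution in the well

Consider the chain with bonds $J_b$ and with
$$V_b=t^2y_b-E\,\mathbf 1_{b=0}, \tag{6.6}$$
where $E$ is a constant to be found. For a positive solution with ratios $w=\psi_{j+1}/\psi_j$, put $F=J(w-1)$. The equation becomes
$$F_b=V_b+\frac{F_{b-1}}{1+F_{b-1}/J_{b-1}}. \tag{6.7}$$

Let $r_*=Q^{-2\gamma}$. Replace $y_b$ and $J_b$ by their Taylor polynomials of degree $Q$. By (6.5) and $\nu-1=\gamma/4$, the relative error for real $|t|\le20r_*$ is at most $e^{-Q}$. On the complex disc of that radius, the polynomials equal their values at $0$ up to a factor $1+O(Q^{-\gamma/2})$.

Put $c_*=\sum_by_b(0)$ and $\varrho=\sum_b1/J_b(0)$, and rescale:
$$t=r_*\tau,\qquad F_{-1}=F_*u,\qquad F_*=r_*\sqrt{c_*/\varrho},\qquad E=c_*r_*^2\epsilon .$$
Let $\zeta=\varrho F_*=Q^{-2\gamma+o(1)}$ and $\hbar=\delta/r_*$. Along one period of $g$ steps, $F_b=F_{-1}+O(\zeta F_*)$. Summing (6.7) over the period therefore gives
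$$u(\tau+\hbar)-u(\tau)=\zeta\big(\tau^2-u^2-\epsilon+\varphi(\tau,u,\epsilon)\big).$$
Here $\varphi=O(Q^{-\gamma/2})$ is holomorphic for $|\tau|,|u|,|\epsilon|\le10$, and real for real arguments.

With $u=-\tau+h$, the equation reads
$$2\tau h-\epsilon=\mathcal R(h,\epsilon):=h^2-\varphi+\frac{h(\tau+\hbar)-h(\tau)-\hbar}{\zeta}.$$
Starting from $(h,\epsilon)=(0,0)$, iterate
$$\epsilon\mapsto-\mathcal R|_{\tau=0},\qquad h\mapsto\frac{\mathcal R-\mathcal R|_{\tau=0}}{2\tau}.$$
Do this $n_*=\lfloor Q^{1-5\gamma}\rfloor$ times, on the discs $|\tau|\le3-j/n_*$. By the maximum principle and Cauchy's estimate, each step multiplies successive differences by at most $O(Q^{-\gamma/2}+n_*\hbar/\zeta)=o(1)$.

We obtain $h,\epsilon=O(Q^{-\gamma/2})$, solving the equation on $|\tau|\le2$ up to an error $e^{-n_*}$. The resulting $E=E(\xi)$ is continuous on $\Xi_{i_*}$.

Let $F^0_b$ and $w^0_b$ be the corresponding functions. They are holomorphic for $|t|\le3r_*/2$, where
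$$F^0_b=F_*\big(-\tau+O(Q^{-\gamma/2})\big),\qquad\sum_b\log w^0_b=\zeta\big(-\tau+O(Q^{-\gamma/2})\big). \tag{6.8}$$

### 6.4. Choice of $\xi$

Define the following continuous maps:

- $\Phi_0=\operatorname{jet}(D_1-ZP)$ on $\Xi_1$, where $D_1$ is the diagonal of level $1$;
- $\Phi_i=\operatorname{jet}(D_{i+1}-D_i)$ on $\Xi_{i+1}$, for the levels $1\le i<i_*$;
- $\Phi_{i_*}=-\operatorname{jet}\big(J_b+J_{b-1}+\mathbf 1_{m>1}J_*t^2-E\mathbf 1_{b=0}\big)$ on $\Xi_{i_*}$.

The free state, Lemma 6.3 and (6.3) give $|\Phi_0|\le e^{-1.45K}$ and $|\Phi_i|\le\varepsilon_i/2$ for $i\ge1$. For the last map we also use $|E|\le J_*$ in Case A and $|E|\le e^{-T}$ in Case B.

The sets $\Xi_i$ are closed. Extend the maps to $\Xi_1$ with the same bounds, by Tietze's theorem. Brouwer's theorem gives $\xi$ with $\xi+\sum_i\Phi_i(\xi)=0$.

If this $\xi$ lies in $\Xi_i$, then $\operatorname{jet}D_i=-\sum_{l\ge i}\Phi_l(\xi)$, which is at most $\varepsilon_i$. By induction $\xi\in\Xi_{i_*}$, and then $\operatorname{jet}D_{i_*}+\Phi_{i_*}=0$. This is exactly (6.6). Fix this $\xi$.

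### 6.5. An exact solution

Call $f>0$ *tame* if $[\log f]_R\le1$ for $R=Q^{C\gamma}$ with an absolute constant $C$. By increasing $C$, we can make this seminorm smaller than any fixed power of $Q^{-\gamma}$.

For $r_*/8\le|t|\le\rho_*/2$, the functions $J_b,V_b,D_b$ are tame, and
$$V_b\ge Q^{-5\gamma}(J_b+J_{b-1}). \tag{6.9}$$
To see this, note that $y_b\ge J_*Q^{-o(1)}$ and $|E|\le t^2y_0/2$. For $|t|\le\rho_*^4$ we have $J_b(t)\le2J_b(0)$, and (6.5) applies. For $|t|\ge\rho_*^4$ the sites are dominated.

Take a cutoff $\chi_1$ equal to $1$ on $|t|\le\rho_*/4$ and to $0$ on $|t|\ge\rho_*/3$. For $t\ge r_*/8$, number the sites consecutively and define a finite continued fraction by
$$\Gamma_j=D_j-\frac{(\chi_1J_j)^2}{\Gamma_{j+1}},\qquad w^1_j=\frac{J_j}{\Gamma_{j+1}}.$$
By induction $\Gamma_j\ge J_{j-1}+V_j$, so $w^1<1$. The ratios $w^1$ solve the equation exactly for $t\le\rho_*/4$.

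The quotient $D_j/\Gamma_j\ge1$ is a diagonal entry of a Neumann series. By (6.9), the rows of its matrix have norm sum at most $1-Q^{-6\gamma}$ at a radius $Q^{C\gamma}$. Hence $D_j/\Gamma_j$ has norm at most $Q^{6\gamma}$, and $w^1$ is tame by (2.1). Define $w^1>1$ for $t\le-r_*/8$ symmetrically, coming from the left.

We compare $w^1$ with $w^0$. On $-r_*\le t\le-r_*/4$ we have $0\le F^1\le1$ and $F^0\ge F_*/8$. One step of (6.7) multiplies their difference by at most $(1+F^0/J)^{-1}$, up to the error of §6.3. So one period multiplies it by at most $e^{-c\zeta}$. The same holds on the right for the reversed recursion. Since $\zeta/\hbar=Q^{1-4\gamma+o(1)}$, we get
$$|w^1_b-w^0_b|\le e^{-2Q^{1-6\gamma}}\qquad(r_*/4\le|t|\le2r_*/3).$$

Let $\theta$ be a cutoff equal to $1$ on $|t|\le r_*/4$ and to $0$ on $|t|\ge r_*/2$. For $|t|\le\rho_*/4$ put
$$w_b=\theta w^0_b+(1-\theta)w^1_b,\qquad p(x_b+t)=J_bw_b+\frac{J_{b-1}}{w_{b-1}}-D_b .$$
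Then $p$ is supported in $|t|\le r_*$, and we extend it by zero. It is bounded in norm at a radius $Q^{C\gamma}$, and $|p|\le e^{-Q^{1-6\gamma}}$. The second bound in (2.2) gives $|p|_s\le e^{-Q^{3/4}}$.

Set
$$v'=v+\chi P+p .$$
By (6.4), $|v'-v|_s\le e^{-\sqrt{Q_0}}$. For $v'$, the ratios $w_b$ define an exact positive solution $\psi$ on each passage through $|t|\le\rho_*/4$.

### 6.6. The new free state and the cancellation

By (6.8), $\sum_b\log w_b$ has a single zero $t_c=o(r_*)$ in $|t|\le r_*/4$. It is positive to the left of $t_c$ and negative to the right. Beyond $r_*/4$, every $w_b$ exceeds $1$ on the left and is below $1$ on the right. Also $\sum_b|\log w_b|=o(1)$ for $|t|\le r_*/4$.

Let $I'$ be the half-open interval of length $\delta$ centered at $x_0+t_c$. Then $\psi$ is nonincreasing away from the visit to $I'$, up to a factor $2$.

Take as runs the passages through $|t|\le2\rho_*^4$, with centers in $I'$. At radius $R'=Q^2$, the sum of $[\log w]_{R'}$ over a run is $o(1)$. The sites with $|t|\ge\rho_*^4$ are $e^{-N_{i_*}}$-dominated by Lemma 6.3, and each end of a run contains $Q^{1-o(1)}$ of them. So Lemma 2.2 applies, with $Q^{1-a}$ in place of $K$ and with $B=Qe^{Cq}$.

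Let $\chi'$ be a cutoff around $x_0$, equal to $1$ on $|t|\le r_*$ and supported in $|t|\le2r_*$. Then $|\chi'|_s\le e^{\sqrt Q}$. Put
$$Z'(t)=\sum_j\chi'(t+j\delta)\frac{\psi(0,t+j\delta)^2}{\psi(0,t)^2}.$$
Then $1\le Z'\le Q^2$ and $[\log Z']_{R'}\le1$.

A run lasts at most $Q/q^2$. By (6.3), the sites outside the runs cost $O(Q_0^{-a})$ in $\Lambda$. Hence $(v',I',\chi',Z')$ is a free state of scale $Q$, with $\Lambda'\ge\Lambda-CQ_0^{-a}$.

Finally, restrict $\psi$ to the passages through $|t|\le\rho_*/5$, normalized by $\psi=1$ at the centers. These vectors have disjoint, non-adjacent supports, and they occur with density $\mu=\delta\ge1/(2Q)$. The reduced operator annihilates them except at the ends of their supports.

For $|t|\ge\rho_*^4$, the outward ratio of $\psi$ on a bond of duration $r$ is at most $2J/D\le e^{-(\Lambda-1)r}$. These bonds last at least $Q/1100$ on each side of the center. So the reduced operator has norm at most $\vartheta=e^{-\Lambda Q/2000}$ on the span of the vectors.

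This is property (3), with $c_0=1/5000$. Proposition 6.1 follows, and with it Theorems 1.3 and 1.1. ∎
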